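\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\def\FF{{\mathbb F}}
\def\QQ{{\mathbb Q}}
\def\XX{{\mathbb X}}
\def\ZZ{{\mathbb Z}}
\def\g{{\gamma}}
\def\G{{\Gamma}}
\def\Acal{{\mathcal A}}
\def\Dcal{{\mathcal D}}
\def\Ecal{{\mathcal E}}
\def\Fcal{{\mathcal F}}
\def\Gcal{{\mathcal G}}
\def\Kcal{{\mathcal K}}
\def\Scal{{\mathcal S}}
\def\Tcal{{\mathcal T}}
\def\Cfrak{{\mathfrak C}}
\def\Efrak{{\mathfrak E}}
\def\Ofrak{{\mathfrak O}}
\def\Qfrak{{\mathfrak Q}}
\def\Sfrak{{\mathfrak S}}
\def\Vfrak{{\mathfrak V}}
\def\Wfrak{{\mathfrak W}}
\def\bK{{\mathbf K}}
\def\bL{{\mathbf L}}
\def\bQ{{\mathbf Q}}
\def\bW{{\mathbf W}}
\def\bGW{{\mathbf{GW}}}
\def\bb{{\mathit{bb}}}
\def\fin{{\mathrm{fin}}}
\def\op{{\mathrm{op}}}
\def\Glo{{\mathrm{Glo}}}
\def\bs{\backslash}
\def\half{\tfrac{1}{2}}
\newcommand\aut{\operatorname{Aut}}
\newcommand\Fun{\operatorname{Fun}}
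\newcommand\Hom{\operatorname{Hom}}
\newcommand\Star{\operatorname{Star}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Pic{\operatorname{Pic}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The integral homotopy type of the Baily-Borel compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen and Looijenga attached to a Baily-Borel compactification a small category
whose classifying space has the same rational cohomology. We show that for every
arithmetic group the homotopy type of the compactification itself is obtained by
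endowing the objects of that category with finite groups of automorphisms. We use
this to determine, away from the prime $2$, the homotopy type of the union of the
Satake compactifications of the moduli spaces $\Acal_g$. It is that of a rational
space: the reduced homology with coefficients in $\ZZ/m$ vanishes for all odd $m$.
In particular, the stability theorem of Charney and Lee fails with integral
coefficients.
\end{abstract}

\maketitle

\section*{Introduction}
Charney and Lee \cite{charneylee} found a category $\Wfrak_g$ of symplectic
lattices whose classifying space has the rational homology of $\Acal_g^\bb$, the
Satake compactification of the coarse moduli space of principally polarized
abelian varieties. They deduced that this homology stabilizes as $g$ grows, and
they computed the limit. Chen and Looijenga \cite{CL} extended the first result
to an arbitrary Baily-Borel compactification $\G\bs\XX^\bb$. Their main theorem
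provides a category $\Wfrak_\G$ which represents a `stacky' homotopy type, and a
map $|B\Wfrak_\G|\to\G\bs\XX^\bb$ which is an isomorphism on rational cohomology.
When $\G$ has torsion, this map is in general not a homotopy equivalence.

The integral results of this kind that we know of either exclude finite isotropy
groups or retain them as part of a stack. \O rsnes Jansen \cite{jansen}
determined the stratified homotopy type of the reductive Borel-Serre
compactification for a neat group (see also \cite{CJ}), and Ebert and
Giansiracusa \cite{EG} determined the homotopy type of the moduli stack of stable
curves. For groups with torsion, Ji, Murty, Saper and Scherk \cite{JMSS} computed
the fundamental group of the Satake compactifications. The later work on the
cohomology of $\Acal_g^\bb$ for large $g$ that we are aware of, such as
\cite{CL2} and \cite{CPT}, has coefficients of characteristic zero.

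We have two main results. The first (Theorem \ref{thm:bb}) says that for every
arithmetic group $\G$ the variety $\G\bs\XX^\bb$ is \emph{homotopy equivalent} to
the classifying space of an explicit category $\Wfrak_\G^\fin$. An object of this
category is an object of $\Wfrak_\G$ together with a finite group of
automorphisms. This follows from a general statement about stratified actions
(Theorem \ref{thm:general}), which also applies to the coarse moduli space of
stable curves.

The second (Theorem \ref{thm:stable}) lies deeper. It uses this model to
determine the homotopy type of $\Acal_\infty^\bb=\bigcup_g\Acal_g^\bb$ away from
$2$:
\[
\Acal^\bb_\infty[\half]\;\simeq\;K(\QQ,2)\times\prod_{r\ge1}K(\QQ^2,4r+2).
\]
Only the prime $2$ is inverted on the left, and yet the right hand side is a
rational space. So all odd torsion in the homology of $\Acal_g^\bb$ eventually
dies, and every class of positive degree eventually becomes divisible by any
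given odd number. The classifying space used by Charney and Lee does not have
this property (Remark \ref{rem:compare}). We do not settle the prime $2$.

Our way of assembling an orbit space from fixed point sets goes back to Elmendorf
\cite{elmendorf}. For the second result we rewrite the model as a colimit, over
all finite groups $G$, of the classifying spaces of the categories of
$G$-objects. This point of view comes from global homotopy theory, see Schwede
\cite{schwede} and Rezk \cite{rezk}. For $\Acal_\infty^\bb$ the terms of the
colimit belong to the Hermitian $K$-theory of integral representations. Away from
$2$ they split into a linear part and a Witt part, an idea due to Karoubi (for
the trivial group it is used by Feng, Galatius and Venkatesh \cite{FGV}). We show
that the colimit of each part vanishes modulo an odd prime. For the linear part
this rests on the Quillen-Lichtenbaum conjecture, proved by Voevodsky and Rost.
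For the Witt part it rests on periodicity and on the foundational results of
\cite{nine} and \cite{MS}.
\\

\emph{Notational conventions.} We write $\G_A$ for the subgroup of $\G$ which
preserves $A$, and $|B\Cfrak|$ for the classifying space of an essentially small
category $\Cfrak$. A group is also regarded as a category with one object, so
that $\Fun(G,\Cfrak)$ is the category of objects of $\Cfrak$ with a $G$-action.
From Section \ref{sec:colimit} on, presheaves and colimits of spaces or spectra
are meant in the sense of $\infty$-categories. For a spectrum $E$ we denote by
$E/p$ its smash product with the Moore spectrum $S/p$, and we say that $E$ is
$n$-connective if $\pi_iE=0$ for $i<n$. The Eilenberg-MacLane spectrum of an
abelian group $M$ is $HM$. The complex and rational representation rings of a
finite group $G$ are $R(G)$ and $R_\QQ(G)$.

\section{Orbit spaces of stratified actions}

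\begin{definition}
Let $\Cfrak$ be a category. The category $\Cfrak^\fin$ has as objects the pairs
$(c,F)$, with $c$ an object of $\Cfrak$ and $F$ a finite subgroup of $\aut(c)$. A
morphism $(c,F)\to(c',F')$ is an orbit $F'f\subset\Hom(c,c')$ such that
$fF\subset F'f$. Composition is induced by that of $\Cfrak$.
\end{definition}

We identify $\Cfrak$ with the full subcategory of pairs $(c,\{1\})$.

Let $X$ be a space with a partition $\Scal$ into strata. We assume that the
closure of a stratum is a union of strata and that the relation $S'\le S$ defined
by $S'\subset\overline S$ is a partial order. We write $\Star(S)$ for the union
of the strata $\ge S$. Let a discrete group $\G$ act on $X$, permuting the
strata. As in \cite[Thm.~1.7]{CL}, we suppose given a system of \emph{link
groups}: subgroups $\G_S^\ell\subset\G$ which fix $S$ pointwise and satisfy
$\G^\ell_{\g S}=\g\G^\ell_S\g^{-1}$, and $\G^\ell_S\subset\G^\ell_{S'}$ for
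$S\ge S'$. Chen and Looijenga associate to these data the category $\Sfrak$ whose
objects are the strata and whose morphisms $S\to S'$ are the cosets
$\G^\ell_{S'}\g$ with $\g S\ge S'$. The automorphism group of $S$ is
$\G(S):=\G_S/\G_S^\ell$, and it acts freely on each set of morphisms with target
$S$.

For a finite subgroup $F\subset\G(S)$, let $\tilde F$ be its preimage in $\G_S$.
A morphism $(S,F)\to(S',F')$ of $\Sfrak^\fin$ is then a coset $\tilde F'\g$ such
that
\begin{equation}\label{eq:morphism}
\g S\ge S'\quad\text{and}\quad\g\tilde F\g^{-1}\subset\tilde F'.
\end{equation}

\begin{theorem}\label{thm:general}
Suppose that for every stratum $S$ the set $\Star(S)$ is open and every finite
subgroup of $\G(S)$ has a fixed point in $S$. Suppose also that for every
$x\in S$:
\begin{enumerate}
\item[(i)] the group $F_x:=\G_x/\G_S^\ell$ is finite;
\item[(ii)] there is a $\G_x$-equivariant contraction of $\Star(S)$ onto $x$
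during which a point of a stratum $S'$ stays in $S'\cup S$;
\item[(iii)] $x$ has a basis of $\G_x$-invariant open neighborhoods
$U\subset\Star(S)$ which are preserved by this contraction and satisfy
$\g U\cap U=\emptyset$ for $\g\notin\G_x$.
\end{enumerate}
Then there are a space $E$ and weak homotopy equivalences
$|B\Sfrak^\fin|\leftarrow E\to\G\bs X$. The same holds for every $\G$-invariant
union of strata, functorially with respect to inclusions.
\end{theorem}

\begin{proof}
We use McCord's criterion \cite[Thm.~6]{mccord}: a map is a weak equivalence if
it is one over each member of a basis of open subsets of the target.

Let $D(S,F)$ be the fixed point set of $\tilde F$ in $\overline S$. By
\eqref{eq:morphism}, a morphism $\tilde F'\g$ defines a map
$D(S',F')\to D(S,F)$, $y\mapsto\g^{-1}y$. So $D$ is a contravariant functor from
$\Sfrak^\fin$ to spaces over $\G\bs X$. Let $E$ be its Bousfield-Kan homotopy
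colimit. It maps to $|B\Sfrak^\fin|$ and to $\G\bs X$. Recall that this
construction preserves objectwise weak equivalences of arbitrary spaces
\cite[App.~A]{DI}.

For the first map it is therefore enough to show that $D(S,F)$ is weakly
contractible. Let $\Scal'$ be the set of strata which meet $D(S,F)$, with the
topology that has the sets $\Scal'_{\ge S'}$ as a basis. These basic sets are
contractible because they have a least element. The space $\Scal'$ is
contractible because it has a greatest element, namely $S$ (here we use that $F$
has a fixed point in $S$). The preimage of $\Scal'_{\ge S'}$ under the evident
map $D(S,F)\to\Scal'$ is the open set $D(S,F)\cap\Star(S')$. Choose
$x\in D(S,F)\cap S'$. Then $\tilde F\subset\G_x$, so the contraction in (ii)
preserves this open set and contracts it onto $x$. By McCord's criterion,
$D(S,F)\to\Scal'$ is a weak equivalence.

For the second map, let $x$ lie in the stratum $S_x$ and let $U$ be as in (iii).
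The image $V$ of $U$ in $\G\bs X$ is open and homeomorphic to $\G_x\bs U$, hence
contractible. Such sets $V$ form a basis. The preimage of $V$ in $E$ is the
homotopy colimit of the functor
\[
D_V(S,F)=\coprod_{\G_x\g\,\in\,\G_x\bs\G}\g^{-1}U\cap D(S,F).
\]
The summand indexed by $\G_x\g$ is homeomorphic to the fixed point set of
$\g\tilde F\g^{-1}$ in $U\cap\overline{\g S}$. If it is nonempty, then
$\g S\ge S_x$ because $U\subset\Star(S_x)$, and $\g\tilde F\g^{-1}\subset\G_x$ by
(iii). Conversely, if these two conditions hold, then that fixed point set
contains $x$ and is contracted onto $x$ by (ii) and (iii). In view of
\eqref{eq:morphism}, collapsing each summand to a point gives an objectwise
homotopy equivalence from $D_V$ to the functor represented by $(S_x,F_x)$. The
homotopy colimit of a representable functor is the classifying space of a
category with a final object, and so is contractible. McCord's criterion now
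shows that $E\to\G\bs X$ is a weak equivalence.

The contractions in (ii) preserve every union of strata which contains $S$. So
the hypotheses pass to $\G$-invariant unions of strata, and the construction of
$E$ is functorial for their inclusions.
\end{proof}

\begin{example}
Let a finite cyclic group $\G$ act on a disk by rotations, with a single stratum
and trivial link group. Then $|B\Sfrak|$ is an infinite lens space. The category
$\Sfrak^\fin$ has a final object, in agreement with the fact that the orbit space
is a disk.
\end{example}

\section{The homotopy type of the coarse moduli space of stable curves}
Let $\G$ be the mapping class group of an oriented surface of genus $g$ with $n$
numbered punctures, where $2-2g-n<0$. The augmented Teichm\"uller space
$\overline\Tcal$ has a stratum $\Tcal_\sigma$ for every multicurve $\sigma$, the
empty one included. We take as its link group the group generated by the Dehn
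twists along the components of $\sigma$. The classifying space of the resulting
category $\Cfrak_{g,n}$ has the homotopy type of the moduli stack of stable
curves (\cite{EG}, \cite[\S2]{CL}).

\begin{theorem}
The coarse moduli space $\overline M_{g,n}=\G\bs\overline\Tcal$ is homotopy
equivalent to $|B\Cfrak_{g,n}^\fin|$.
\end{theorem}

\begin{proof}
The stars of the strata are open, and finite subgroups of $\G(\Tcal_\sigma)$ have
fixed points in $\Tcal_\sigma$ by Nielsen realization \cite{kerckhoff}. The
Weil-Petersson metric makes $\overline\Tcal$ a CAT(0) space on which $\G$ acts by
isometries, and the interior of a geodesic from $\Tcal_\tau$ to $\Tcal_\sigma$
lies in $\Tcal_{\tau\cap\sigma}$ \cite{wolpert}. So the geodesic contraction onto
$x\in\Tcal_\sigma$ satisfies (ii) and preserves the balls centered at $x$. The
point $x$ has a neighborhood $U$ such that the $\g$ with
$\g U\cap U\neq\emptyset$ form finitely many cosets of the link group
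\cite[\S2]{HK}. This gives (i), and it gives (iii) for small balls. Theorem
\ref{thm:general} now applies. Since a projective variety can be triangulated, we
get a homotopy equivalence.
\end{proof}

\section{The integral homotopy type of a Baily-Borel compactification}
We adopt the setting of \cite[\S3]{CL}. So $\Gcal$ is a connected almost
$\QQ$-simple group whose symmetric space $\XX$ has an invariant complex
structure, and $\G\subset\Gcal(\QQ)$ is an arithmetic subgroup. The Satake
extension $\XX^\bb$ has a stratum $\XX(P)$ for every maximal proper
$\QQ$-parabolic subgroup $P$, and the open stratum $\XX$, which corresponds to
the whole group. The stabilizer of $\XX(P)$ in $\G$ is $\G\cap P$. The link group
is $\G\cap P^\ell$, where $P^\ell\subset P$ is the preimage of the linear factor
of the Levi quotient. It has finite index in the group of elements of $\G$ which
fix $\XX(P)$ pointwise, and it is trivial for the open stratum. The associated
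category $\Sfrak$ is the \emph{Charney-Lee category} $\Wfrak_\G$ of \cite{CL}.

We need the following standard properties of the Satake topology. For the first
three see \cite[\S3]{CL} and \cite[Ch.~III]{amrt}. The last is part of
\cite[Thm.~4.9]{BB}.
\begin{enumerate}
\item[(S$_1$)] The stratum $\XX(P)$ is a bounded symmetric domain (possibly a
point) on which $\G(P)=(\G\cap P)/(\G\cap P^\ell)$ acts properly by isometries.
Its star is open.
\item[(S$_2$)] The geodesic flow towards $\XX(P)$ is a $(\G\cap P)$-equivariant
deformation of the identity of $\Star(\XX(P))$ into a retraction $\pi_P$ onto
$\XX(P)$, parametrized by $[0,\infty]$. It preserves the fibers of $\pi_P$, and
at finite times it preserves the strata.
\item[(S$_3$)] There is a family of $(\G\cap P)$-invariant open neighborhoods $N$
of $\XX(P)$ in its star, each preserved by this flow (those defined by the
invariant cocores), such that for $x\in\XX(P)$ the sets $N\cap\pi_P^{-1}B$, with
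$B\subset\XX(P)$ an open ball centered at $x$, form a neighborhood basis of $x$.
\item[(S$_4$)] Every $x\in\XX^\bb$ has a neighborhood $U$ with
$\g U\cap U=\emptyset$ for all $\g\in\G\smallsetminus\G_x$.
\end{enumerate}

\begin{theorem}\label{thm:bb}
For every arithmetic subgroup $\G\subset\Gcal(\QQ)$, the Baily-Borel
compactification $\G\bs\XX^\bb$ is homotopy equivalent to $|B\Wfrak_\G^\fin|$.
More generally, every union of strata of $\G\bs\XX^\bb$ is weakly equivalent to
the classifying space of the corresponding full subcategory of $\Wfrak_\G^\fin$,
compatibly with inclusions.
\end{theorem}

\begin{proof}
We check the hypotheses of Theorem \ref{thm:general}. By (S$_1$) the stars are
open and (i) holds. A finite subgroup of $\G(P)$ fixes a point of $\XX(P)$ by
Cartan's theorem. Given $x\in\XX(P)$, we first retract $\Star(\XX(P))$ onto
$\XX(P)$ by the flow of (S$_2$), and then contract $\XX(P)$ along the geodesics
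through $x$. This contraction satisfies (ii). The sets $N\cap\pi_P^{-1}B$ of
(S$_3$) are $\G_x$-invariant and are preserved by both stages. The small ones
satisfy (iii) by (S$_4$). Finally, $\G\bs\XX^\bb$ is a projective variety and so
can be triangulated.
\end{proof}

\section{A colimit over all finite groups}\label{sec:colimit}
Let $\Glo$ be the $(2,1)$-category of finite groups, with mapping groupoids
$\Fun(G,G')$. So its $1$-morphisms are the homomorphisms and its $2$-morphisms
are given by conjugation. For a prime $p$, let $\Glo_p$ be the full subcategory
of $p$-groups, the trivial group $1$ included. For a presheaf $E$ of spaces or
spectra on $\Glo$ we put
\[
\Pi E:=\varinjlim_{G\in\Glo^\op}E(G),\qquad
\Pi_pE:=\varinjlim_{G\in\Glo_p^\op}E(G).
\]
The latter only requires $E$ to be defined on $\Glo_p$. Both functors preserve
colimits. A category $\Cfrak$ defines a presheaf
$\underline\Cfrak:G\mapsto|B\Fun(G,\Cfrak)|$. When $\Cfrak$ is a finite group,
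this presheaf is representable, and so $\Pi\underline\Cfrak$ is contractible.

\begin{proposition}\label{prop:colimit}
Suppose that $\aut(c')$ acts freely on $\Hom(c,c')$ for all objects $c,c'$ of
$\Cfrak$. Then $\Pi\underline\Cfrak\simeq|B\Cfrak^\fin|$. Likewise,
$\Pi_p\underline\Cfrak$ is the classifying space of the full subcategory of pairs
$(c,F)$ with $F$ a $p$-group.
\end{proposition}

\begin{proof}
The colimit is the classifying space of the Grothendieck construction $\Efrak$ of
$G\mapsto\Fun(G,\Cfrak)$ \cite[\S3.3.4]{HTT}. An object of this $(2,1)$-category
is a triple $(G,c,\rho:G\to\aut(c))$. A morphism to $(G',c',\rho')$ is a pair
$(\phi:G\to G',f:c\to c')$ with $f\rho(a)=\rho'(\phi(a))f$ for all $a\in G$. The
$2$-morphisms are given by the action of $G'$ on such pairs, where $b\in G'$
sends $(\phi,f)$ to $(b\phi b^{-1},\rho'(b)f)$.

Suppose that $\rho'$ is injective. By the freeness assumption, $f$ occurs in such
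a pair if and only if $f\rho(G)\subset\rho'(G')f$, it then determines $\phi$, and
$G'$ acts freely on the pairs. So the groupoid of morphisms is equivalent to the
set of morphisms $(c,\rho(G))\to(c',\rho'(G'))$ of $\Cfrak^\fin$. This shows that
the triples with injective $\rho$ form a full subcategory of $\Efrak$ equivalent
to $\Cfrak^\fin$, and that replacing $G$ by $\rho(G)$ is left adjoint to its
inclusion. An adjunction gives a homotopy equivalence of classifying spaces. The
argument for $p$-groups is the same.
\end{proof}

\begin{lemma}\label{lemma:Pi}
Let $E$ be a presheaf of spectra.
\begin{enumerate}
\item[(a)] If $E$ is connective, then
$\Pi\Omega^\infty E\simeq\Omega^\infty\Pi E$.
\item[(b)] The map $\Pi_pE\to\Pi E$ is a $p$-local equivalence, and
$E(1)\to\Pi E$ is a rational equivalence.
\item[(c)] If $E$ is $n$-connective, then so is $\Pi_pE$, and
$\pi_nE(1)\to\pi_n\Pi_pE$ is an isomorphism. If $E$ is constant, then
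$E(1)\simeq\Pi_pE$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\Glo$ has finite products, $\Glo^\op$ is sifted. On connective spectra
$\Omega^\infty$ preserves sifted colimits \cite[Prop.~1.4.3.9]{HA}.

(b) All functors involved preserve colimits and shifts, so we may assume that
$E=\Sigma^\infty_+\underline G$ for a finite group $G$. As $\Pi\underline G$ is
contractible, we must show that $|BG|$ is $\QQ$-acyclic, which is clear, and that
$\Pi_p\underline G$ is $\ZZ_{(p)}$-acyclic. By Proposition \ref{prop:colimit} the
latter space is $|B\Ofrak|$, where $\Ofrak$ is the category of $G$-sets $G/P$
with $P$ a $p$-subgroup. Its acyclicity is well known, and we recall the reason.
The homotopy colimit $Y$ of these $G$-sets is a $G$-CW complex with
$G\bs Y=|B\Ofrak|$, in which every $p$-subgroup has a contractible fixed point
set. So if $P$ is a Sylow $p$-subgroup, then $Y$ is $P$-equivariantly
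contractible and $P\bs Y$ is contractible. By the transfer, the
$\ZZ_{(p)}$-homology of $G\bs Y$ is a summand of that of $P\bs Y$.

(c) The group $\pi_n\Pi_pE$ is the colimit of the groups $\pi_nE(G)$ over the
homotopy category of $\Glo_p^\op$, in which $1$ is a final object. The last
assertion holds because $\Glo_p$ has a final object and so has a contractible
classifying space.
\end{proof}

\begin{remark}
By Theorem \ref{thm:bb} and Proposition \ref{prop:colimit} we have
$\G\bs\XX^\bb\simeq\Pi\underline{\Wfrak}_\G$. Part (b) thus gives back the
rational homology equivalence $|B\Wfrak_\G|\to\G\bs\XX^\bb$ of Chen and
Looijenga. If no $\G(P)$ has an element of order $p$, then
$\underline{\Wfrak}_\G$ is constant on $\Glo_p$ and we get a
$\ZZ_{(p)}$-homology equivalence.
\end{remark}

For a commutative ring $B$, let $\bK_B(G)$ be the connective $K$-theory spectrum
of the exact category of finitely generated projective $B$-modules with a
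$G$-action. This defines a presheaf on $\Glo$. If $|G|$ is invertible in $B$,
then $\bK_B(G)=K(B[G])$. Both vanishing results of the next section come from the
following computation.

\begin{lemma}\label{lemma:key}
Let $k$ be the algebraic closure of a finite field of characteristic $\ne p$.
\begin{enumerate}
\item[(a)] The spectrum $\Pi_p\tau_{\ge2}(\bK_k/p)$ has homotopy in degree $2$
only.
\item[(b)] The spectrum $\Pi_pH(R/p)$ has homotopy in degrees $0$ and $3$ only.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Vfrak$ be the groupoid of finite dimensional $k$-vector spaces. Direct sum
makes $\underline\Vfrak$ a presheaf of $E_\infty$-monoids. The group $\GL_n(k)$
is a filtered union of finite groups. So the presheaf it defines is a filtered
colimit of representable ones, and $\Pi$ takes it to a contractible space. Hence
$\Pi\underline\Vfrak$ is the discrete monoid $\ZZ_{\ge0}$. Sifted colimits of
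$E_\infty$-monoids are computed on the underlying spaces, and group completion
preserves colimits. So $\Pi$ takes the group completion of $\underline\Vfrak$ to
$H\ZZ$. On $\Glo_p$ that group completion is $\bK_k$, by Maschke's theorem. Lemma
\ref{lemma:Pi}(b) now gives
\[
\Pi_p(\bK_k/p)\simeq H\FF_p.
\]

By Quillen \cite{quillen72}, the $p$-completion of $K(k)$ has homotopy ring
$\ZZ_p[\beta]$ with $\beta$ of degree $2$. The presheaf $\bK_k$ is a module over
$K(k)$, and its value on a $p$-group is the free module on the irreducible
representations. So multiplication by $\beta$ gives an equivalence
$\Sigma^2\bK_k/p\simeq\tau_{\ge2}(\bK_k/p)$ of presheaves on $\Glo_p$. This
proves (a). The cofiber of $\beta:\Sigma^2\bK_k/p\to\bK_k/p$ is
$H(\pi_0\bK_k/p)$, and Brauer characters identify the presheaf $\pi_0\bK_k$ on
$\Glo_p$ with $R$. So $\Pi_pH(R/p)$ is the cofiber of a map
$\Sigma^2H\FF_p\to H\FF_p$, which proves (b).
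\end{proof}

\section{The homotopy type of the Satake compactification of $\Acal_g$ in the limit}
The \emph{Giffen category} $\Wfrak_\infty$ has the unimodular symplectic lattices
as its objects. A morphism $M\to M'$ consists of a primitive isotropic sublattice
$I\subset M$ and an isometry $I^\perp/I\cong M'$. Note that $\aut(M')$ acts
freely on the set of these. Let $\Wfrak_g$ be the full subcategory of lattices of
rank $\le2g$. It is equivalent to $\Wfrak_\G$ for $\G=\Sp_{2g}(\ZZ)$
\cite[\S4]{CL}.

The points of $\Acal_g^\bb$ are the isomorphism classes of principally polarized
abelian varieties of dimension $\le g$, and $\Acal_g^\bb$ is the boundary of
$\Acal^\bb_{g+1}$. We give the union $\Acal_\infty^\bb$ the colimit topology.

\begin{proposition}\label{prop:Ag}
For $0\le g\le\infty$, the space $\Acal_g^\bb$ is weakly equivalent to
$|B\Wfrak_g^\fin|$, compatibly with the inclusions.
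\end{proposition}

\begin{proof}
Let $\XX(M)$ be the Siegel space of $M$. The closure of the stratum of
$\XX(M)^\bb$ attached to $I$ is $\XX(I^\perp/I)^\bb$. So the functor $D$ in the
proof of Theorem \ref{thm:general} corresponds to the functor on $\Wfrak_g^\fin$
which assigns to $(M,F)$ the fixed point set of $F$ in $\XX(M)^\bb$. This
description does not involve $g$. Hence the weak equivalences of Theorem
\ref{thm:bb} for finite $g$ commute with the inclusions, and we may pass to the
colimit.
\end{proof}

The product of abelian varieties defines continuous maps
$\Acal_g^\bb\times\Acal_{g'}^\bb\to\Acal_{g+g'}^\bb$ \cite[\S4]{CL}. As the
$\Acal_g^\bb$ are compact, these make $\Acal_\infty^\bb$ a path connected
commutative topological monoid. Such a monoid is weakly equivalent to a product
of Eilenberg-MacLane spaces \cite[Cor.~4K.7]{hatcher}, so its weak homotopy type
is determined by its homotopy groups.

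\begin{theorem}\label{thm:stable}
The homotopy groups of $\Acal_\infty^\bb$ are uniquely $p$-divisible for every
odd prime $p$. The localization of $\Acal_\infty^\bb$ away from $2$ is weakly
equivalent to $K(\QQ,2)\times\prod_{r\ge1}K(\QQ^2,4r+2)$.
\end{theorem}

\begin{corollary}\label{cor:stable}
Let $m$ be an odd positive integer.
\begin{enumerate}
\item[(a)] For every $g$ there is a $g'>g$ such that the inclusion
$\Acal_g^\bb\subset\Acal_{g'}^\bb$ is zero on reduced homology with coefficients
in $\ZZ/m$.
\item[(b)] For $n>0$ we have
$\varinjlim_gH_n(\Acal_g^\bb;\ZZ[\half])=\varinjlim_gH_n(\Acal_g^\bb;\QQ)$.
Whenever this is nonzero, for instance for $n=2$, the sequence
$H_n(\Acal_g^\bb;\ZZ)$ does not stabilize.
\end{enumerate}
\end{corollary}

\begin{proof}
By the theorem, the reduced homology of $\Acal_\infty^\bb$ with coefficients in
$\ZZ[\half]$ is a $\QQ$-vector space. Both assertions follow, because the total
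homology of each $\Acal_g^\bb$ is finitely generated.
\end{proof}

Since $\Acal_1^\bb$ is connected, the inclusion
$\Acal_g^\bb\subset\Acal_{g+1}^\bb$ is homotopic to the product with an elliptic
curve. So the corollary applies to that stabilization map as well.

The rest of this section proves Theorem \ref{thm:stable}. We fix an odd prime
$p$.

\subsection*{Passage to spectra}
Let $\Qfrak$ be the category whose objects are the finitely generated free
abelian groups, and in which a morphism $N\to N'$ consists of primitive subgroups
$N_1\subset N_2\subset N$ and an isomorphism $N_2/N_1\cong N'$. Direct sum makes
$\Wfrak_\infty$ and $\Qfrak$ symmetric monoidal. We have three symmetric monoidal
functors, where ${}^\circ$ denotes the annihilator in the dual:
\[
\begin{array}{lll}
f:\Wfrak_\infty\to\Qfrak, & M\mapsto M, & I\mapsto(I\subset I^\perp);\\
\delta:\Qfrak\to\Qfrak, & N\mapsto N^\vee, &
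(N_1\subset N_2)\mapsto(N_2^\circ\subset N_1^\circ);\\
h:\Qfrak\to\Wfrak_\infty, & N\mapsto N\oplus N^\vee, &
(N_1\subset N_2)\mapsto N_1\oplus N_2^\circ.
\end{array}
\]
They satisfy $\delta^2\cong1$, $\delta f\cong f$ and $fh\cong1\oplus\delta$.

Let $\Ecal_G$ be the exact category of $\ZZ[G]$-lattices. Then $\Fun(G,\Qfrak)$
is the opposite of Quillen's $Q$-construction of $\Ecal_G$, and
$\Fun(G,\Wfrak_\infty)$ is the opposite of its Hermitian $Q$-construction for
skew-symmetric forms \cite[\S4]{schlichting}. Their classifying spaces are
grouplike $E_\infty$-monoids. Indeed, the first is connected, and in the second
$(M,-\omega)$ is an inverse of $(M,\omega)$, because the diagonal is an invariant
Lagrangian of their sum. We thus get presheaves of connective spectra
$\bQ=\Sigma\bK_\ZZ$ and $\bW$ on $\Glo$, related by maps $f$, $\delta$ and $h$.
Propositions \ref{prop:Ag} and \ref{prop:colimit} and Lemma \ref{lemma:Pi}(a)
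give
\begin{equation}\label{eq:loop}
\Acal_\infty^\bb\simeq\Omega^\infty\Pi\bW.
\end{equation}

Let $\bQ^\delta$ be the mapping telescope of $1+\delta:\bQ\to\bQ$. Its homotopy
groups are the $\delta$-invariants of those of $\bQ[\half]$. We define $\bL$ by
the fiber sequence
\begin{equation}\label{eq:fiber}
\bL\to\bW[\half]\xrightarrow{f}\bQ^\delta,
\end{equation}
and we call $\bQ^\delta$ the \emph{linear part} and $\bL$ the \emph{Witt part}.
The relations $\delta f=f$ and $fh=1+\delta$ show that the image of
$\pi_n\bW[\half]$ in $\pi_n\bQ[\half]$ is exactly the group of
$\delta$-invariants. Hence
\begin{equation}\label{eq:kernel}
\pi_n\bL=\ker(f:\pi_n\bW\to\pi_n\bQ)[\half].
\end{equation}

\subsection*{The linear part}
Put $A=\ZZ[1/p]$. We use the following facts about $B=A[\zeta]$, where $\zeta$ is
a root of unity of $p$-power order (possibly $\zeta=1$).
\begin{enumerate}
\item[(E$_1$)] The \'etale $p$-cohomological dimension of $B$ is at most $2$. As
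there is only one prime above $p$, class field theory shows that the Brauer group
of $B$ has no $p$-torsion. So $H^2(B,\mu_p)\cong\Pic(B)/p$, a finite group.
\item[(E$_2$)] The \'etale sheafification $\Kcal$ of $K/p$ on
$\operatorname{Spec}B$ is the limit of its Postnikov tower \cite[Thm.~1.3]{CM}.
Its nonzero homotopy sheaves are $\pi_{2j}\Kcal=\mu_p^{\otimes j}$ for $j\ge0$,
and its stalk at a geometric point with residue field $k$ is $K(k)/p$
(Gabber-Suslin rigidity \cite{gabber}).
\item[(E$_3$)] The map $\pi_n(K(B)/p)\to\pi_nR\G(B,\Kcal)$ is bijective for
$n\ge1$ and injective for $n=0$. This is the Quillen-Lichtenbaum conjecture, in
the form given in \cite[Thm.~1.2]{CM}.
\end{enumerate}

For $B=\ZZ$ or $A$, let $\tilde\bK_B$ be the fiber of the map
$\bK_B\to HR_\QQ$ given on $\pi_0$ by tensoring with $\QQ$.

\begin{proposition}\label{prop:linear}
We have $\Pi_p(\tilde\bK_\ZZ/p)=0$ and $\Pi_p(\bQ^\delta/p)=0$.
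\end{proposition}

\begin{proof}
\emph{Step 1: an \'etale description of $\tilde\bK_A/p$.}
Let $G$ be a $p$-group. As $p$ is odd, $\QQ[G]$ is a product of matrix algebras
over fields $\QQ(\zeta_i)$, with $\zeta_i$ of $p$-power order \cite{roquette}.
The order $A[G]$ is maximal and hence Morita equivalent to its center
$\prod_iB_i$, where $B_i=A[\zeta_i]$ is finite \'etale over $A$. Let $\Kcal_G$ be
the hypercomplete \'etale sheaf on $\operatorname{Spec}A$ associated with
$B\mapsto\bK_B(G)/p$. It is functorial in $G\in\Glo_p^\op$. For fixed $G$ it is
the sum of the direct images of the sheaves $\Kcal$ on the
$\operatorname{Spec}B_i$.

The composite $\bK_A(G)/p\to R\G(A,\Kcal_G)\to R\G(A,H\pi_0\Kcal_G)$ has a
connective source and a target without homotopy in positive degrees. As a map of
presheaves it is therefore determined by its effect on $\pi_0$. There it takes
the rank over each $B_i$, and so it factors through $R_\QQ(G)/p$. Passing to
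fibers we get a map of presheaves on $\Glo_p$
\begin{equation}\label{eq:etale}
\tilde\bK_A(G)/p\to R\G(A,\tau_{\ge2}\Kcal_G).
\end{equation}
Both sides are connective. In degrees $\ge1$ the map is bijective by (E$_3$). In
degree $0$ it is a map $\bigoplus_i\Pic(B_i)/p\to\bigoplus_iH^2(B_i,\mu_p)$,
which is injective by (E$_3$) and hence bijective by (E$_1$). So
\eqref{eq:etale} is an equivalence.

\emph{Step 2: its colimit.}
On hypercomplete sheaves whose homotopy sheaves are $p$-primary torsion, the
functor $R\G(A,-)$ preserves colimits. Indeed, it is exact, and it preserves
direct sums because \'etale cohomology does and the descent spectral sequence has
only three columns. So $\Pi_p(\tilde\bK_A/p)\simeq R\G(A,\Fcal)$, where $\Fcal$
is the colimit over $\Glo_p^\op$ of the sheaves $\tau_{\ge2}\Kcal_G$.

Consider a geometric point over a closed point of $\operatorname{Spec}A$. Its
residue field $k$ is as in Lemma \ref{lemma:key}. By (E$_2$), reduction to $k$
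identifies the stalk of $\Kcal_G$ with $\bK_k(G)/p$, naturally in $G$. So the
stalk of $\Fcal$ is $\Pi_p\tau_{\ge2}(\bK_k/p)$. By Lemmas \ref{lemma:key}(a) and
\ref{lemma:Pi}(c), it has homotopy in degree $2$ only, and the map
$\tau_{\ge2}\Kcal_1\to\Fcal$ is bijective on $\pi_2$ of this stalk. Since $A$ is
of finite type over $\ZZ$, the stalks at closed points detect isomorphisms of
abelian sheaves. We thus have a fiber sequence
\[
\tau_{\ge4}\Kcal_1\to\tau_{\ge2}\Kcal_1\to\Fcal\simeq\Sigma^2H\mu_p.
\]
Now $H^0(A,\mu_p)=H^2(A,\mu_p)=0$, and $R\G(A,\tau_{\ge4}\Kcal_1)$ is
$2$-connective. It follows that $\Pi_p(\tilde\bK_A/p)$ has homotopy in degree $1$
only, and that
\begin{equation}\label{eq:units}
A^\times\otimes\FF_p=\pi_1(\tilde\bK_A(1)/p)\to\pi_1\Pi_p(\tilde\bK_A/p)
\end{equation}
is an isomorphism.

\emph{Step 3: from $A$ to $\ZZ$.}
By Quillen's resolution and localization theorems \cite{quillen73}, the fiber of
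$\bK_\ZZ(G)\to\bK_A(G)$ is the $K$-theory of the category of finite $G$-modules
of $p$-power order. For a $p$-group the only simple object of this category is
the trivial module $\FF_p$. By d\'evissage, inflation from the trivial group
identifies the fiber with the constant presheaf $K(\FF_p)$. As
$K(\FF_p)/p=H\FF_p$ \cite{quillen72}, we obtain a fiber sequence
\[
\Pi_p(\tilde\bK_\ZZ/p)\to\Pi_p(\tilde\bK_A/p)\xrightarrow{\partial}\Sigma H\FF_p.
\]
The composite of \eqref{eq:units} with $\pi_1\partial$ is, up to sign, the
$p$-adic valuation $A^\times\otimes\FF_p\to\FF_p$, which is bijective. So
$\partial$ is an equivalence and $\Pi_p(\tilde\bK_\ZZ/p)=0$.

\emph{Step 4: duality.}
By Step 3, the map $r:\bQ\to\Sigma HR_\QQ$ becomes an equivalence after applying
$\Pi_p(-/p)$. The class of a lattice $N$ in $\pi_1\bQ(G)=K_0(\Ecal_G)$ is the
loop formed by the two morphisms $N\to0$ given by $(0\subset0)$ and
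$(N\subset N)$. The functor $\delta$ interchanges these two types, so
$\delta[N]=-[N^\vee]$. Rational representations of a finite group are self-dual.
Hence $r(1+\delta)$ is zero on $\pi_1$. As $\bQ$ is $1$-connective,
$r(1+\delta)$ is then null as a map of presheaves. It follows that $1+\delta$ is
null on $\Pi_p(\bQ/p)$, so that its telescope $\Pi_p(\bQ^\delta/p)$ vanishes.
\end{proof}

\subsection*{The Witt part}
Let $\bGW(G)$ be the fiber of $f:\bW(G)\to\bQ(G)$. This is the connective
Grothendieck-Witt spectrum of $\Ecal_G$ for skew-symmetric forms
\cite[\S4]{schlichting}. The connecting map $K_n(\Ecal_G)\to\pi_n\bGW(G)$ has the
same image as the hyperbolic map, by naturality with respect to the form functor
$\Ecal_G\times\Ecal_G^\op\to\Ecal_G$. We use three results about Poincar\'e
$\infty$-categories, none of which requires $2$ to be invertible.
\begin{enumerate}
\item[(H$_1$)] Let $\Dcal_G$ be the bounded derived $\infty$-category of
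$\Ecal_G$, and $\Psi$ the nonabelian derived functor of the functor of invariant
skew-symmetric forms. Then $(\Dcal_G,\Psi)$ is a Poincar\'e $\infty$-category,
and $\bGW(G)$ is the connective cover of $\mathrm{GW}(\Dcal_G,\Psi)$. This
comparison is natural for form functors (Marlowe-Schlichting
\cite[Thms.~1 and 2]{MS}).
\item[(H$_2$)] For every Poincar\'e $\infty$-category there is a natural fiber
sequence $\mathrm K_{hC_2}\to\mathrm{GW}\to\mathrm L$. Its first map is the
hyperbolic map, and it splits after inverting $2$ \cite[Main Theorem]{nine}.
\item[(H$_3$)] If $\Tcal\subset\Dcal$ is a thick subcategory of a Poincar\'e
$\infty$-category $(\Dcal,\Psi)$ which is closed under the duality, then the left
Kan extension $\bar\Psi$ of $\Psi$ is a Poincar\'e structure on $\Dcal/\Tcal$,
and $\mathrm L(\Tcal,\Psi)\to\mathrm L(\Dcal,\Psi)\to
\mathrm L(\Dcal/\Tcal,\bar\Psi)$ is a fiber sequence \cite[\S\S1.1, 4.4]{nine}.
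\end{enumerate}

Let $v:\Sigma^{2p-2}S/p\to S/p$ be the Adams map \cite{adams}, which induces an
isomorphism on topological $K$-theory. For every spectrum $E$ it gives maps
$v:\pi_n(E/p)\to\pi_{n+2p-2}(E/p)$.

\begin{proposition}\label{prop:witt}
Let $G$ be a $p$-group.
\begin{enumerate}
\item[(a)] The group $\pi_n\bL(G)$ is zero if $n$ is negative or odd. For
$j\ge0$, the group $\pi_{2j}\bL(G)$ is isomorphic, naturally in $G$, to the
$(-1)^{j+1}$-eigenspace of complex conjugation in $R(G)[\half]$.
\item[(b)] The map $v:\pi_n(\bL(G)/p)\to\pi_{n+2p-2}(\bL(G)/p)$ is bijective for
$n\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:kernel}, the map $\bGW(G)[\half]\to\bL(G)$ identifies $\pi_n\bL(G)$
with the cokernel of the hyperbolic map. By (H$_1$) and (H$_2$), $\bL(G)$ is
therefore the connective cover of $\mathrm L(\Dcal_G,\Psi)[\half]$, and on
homotopy groups this identification is natural in $G$. We show that we may pass
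from $\ZZ$ to $\QQ$.

Multiplication by an integer $a$ on an object $X$ induces an endomorphism $a^*$
of $\Psi(X)$. On the functor of skew-symmetric forms on chain complexes, the
natural transformations $a^*$ and $a^2$ coincide. The same is then true for its
derived functor, so that
\begin{equation}\label{eq:square}
a^*=a^2\quad\text{on }\pi_*\Psi(X).
\end{equation}
Every finitely generated $\ZZ[G]$-module has a two-term resolution by lattices.
So $\Dcal_G$ is the bounded derived category of finitely generated
$\ZZ[G]$-modules. Let $\Tcal$ be the subcategory of complexes with finite
homology. It is thick and closed under the duality, and $\Dcal_G/\Tcal$ is the
bounded derived category of finitely generated $\QQ[G]$-modules.

We claim that $8$ annihilates $\mathrm L_n(\Tcal,\Psi)$ for all $n$. This is the
classical argument with four squares. An element is represented by a pair
$(X,q)$, with $X\in\Tcal$ and $q\in\pi_n\Psi(X)$ nondegenerate, and its negative
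is represented by $(X,-q)$. Some integer $m\ge2$ annihilates the identity of $X$,
and then $m^2q=0$ by \eqref{eq:square}. Multiplication by an integral quaternion
of norm $m^2-1$ is given by an integral $4\times4$ matrix $T=(t_{ij})$ with
$T^tT=TT^t=m^2-1$. So $T$ is an automorphism of $X^4$. The group $\pi_n\Psi(X^4)$
is the sum of four copies of $\pi_n\Psi(X)$ and six copies of $\pi_nB(X,X)$,
where $B$ is the bilinear part of $\Psi$. Let $b$ be the bilinear form underlying
$q$. The components of $T^*(q^{\oplus4})$ are
\[
\textstyle\sum_it_{ij}^2\,q=-q\quad\text{and}\quad
\sum_it_{ij}t_{ik}\,b=0\quad(j<k).
\]
Hence $(X,q)^{\oplus4}\cong(X,-q)^{\oplus4}$, which proves the claim. By (H$_3$),
we have $\mathrm L(\Dcal_G,\Psi)[\half]\simeq
\mathrm L(\Dcal_G/\Tcal,\bar\Psi)[\half]$.

The values of $\bar\Psi$ are filtered colimits of values of $\Psi$, so
\eqref{eq:square} holds for $\bar\Psi$. Consider the cofiber sequence
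$\bar B(X,X)_{hC_2}\to\bar\Psi(X)\to\Lambda(X)$ formed by the bilinear and linear
parts of $\bar\Psi$. All its homotopy groups are $\QQ$-vector spaces. The
endomorphism $2^*$ acts as $4$ on those of the first two terms and as $2$ on
those of the third. So $\Lambda=0$, and $\bar\Psi$ is the usual Poincar\'e
structure for skew-hermitian forms over $\QQ[G]$.

The $L$-groups of this semisimple algebra are classical. They vanish in odd
degrees. In degree $2j$ we have the Witt group of $G$-invariant
$(-1)^{j+1}$-symmetric forms on rational representations. By Morita equivalence
this is a sum of Witt groups of hermitian or skew-hermitian forms over the fields
$\QQ(\zeta_i)$ with complex conjugation. For each of these, the signatures at the
infinite places give an isomorphism after inverting $2$ (see
\cite[Ch.~10]{scharlau}). Taken together, these signatures make up the
$G$-signature, which takes values in the $(-1)^{j+1}$-eigenspace of $R(G)$ and
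commutes with pull-back along group homomorphisms. This proves (a).

The spectrum $\mathrm L(\Dcal_G/\Tcal,\bar\Psi)[\half]$ is a module over
$\mathrm L^s(\ZZ)[\half]$, and the latter is equivalent to $KO[\half]$ (a result
going back to Sullivan, see \cite{LN}). So $v$ acts bijectively on its homotopy
groups modulo $p$. Its homotopy groups are torsion free, so passing to the
connective cover does not change the groups modulo $p$ in degrees $\ge0$. This
proves (b).
\end{proof}

\subsection*{Conclusion of the argument}
We now play the periodicity of the Witt part against the fact that
$\Acal_\infty^\bb$ is a product of Eilenberg-MacLane spaces.

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Put $Z=\Pi\bW$. By \eqref{eq:loop}, $Z$ is $1$-connective, and for the first
assertion we must show that $\pi_n(Z/p)=0$ for $n\ge1$. Lemma \ref{lemma:Pi}(b),
the sequence \eqref{eq:fiber} and Proposition \ref{prop:linear} show that the
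maps
\[
\Pi_p\bL\to\Pi_p\bW[\half]\to Z[\half]
\]
are equivalences modulo $p$. So if $V$ is the cofiber of the Adams map, then
$Z\wedge V\simeq\Pi_p(\bL\wedge V)$.

By Proposition \ref{prop:witt}, the homotopy presheaves of $\bL\wedge V$ on
$\Glo_p$ vanish outside the degrees $0,2,\dots,2p-4$, and each of them is a
direct summand of $R/p$. We apply $\Pi_p$ to the finite Postnikov tower of
$\bL\wedge V$ and use Lemma \ref{lemma:key}(b). This gives
\[
\pi_i(Z\wedge V)=0\quad\text{for }i>(2p-4)+3=2p-1.
\]
The exact sequence
\[
\pi_{n+2p-1}(Z\wedge V)\to\pi_n(Z/p)\xrightarrow{v}\pi_{n+2p-2}(Z/p)
\]
then shows that $v$ is injective on $\pi_n(Z/p)$ for all $n\ge1$.

On the other hand, $v$ is zero on $\pi_n(Z/p)$ when $n$ is large. Indeed, by
Spanier-Whitehead duality and \eqref{eq:loop}, $\pi_n(Z/p)$ is the group of
pointed homotopy classes of maps from the Moore space $P^n=S^{n-1}\cup_pe^n$ to
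$\Acal_\infty^\bb$. For large $n$ the operator $v$ is composition with a map of
spaces $P^{n+2p-2}\to P^n$. For dimension reasons this map is zero on reduced
cohomology with any coefficients. Its composite with a map to a product of
Eilenberg-MacLane spaces is therefore null.

So for $n\ge1$ a high power of $v$ is both injective and zero on $\pi_n(Z/p)$,
and this group vanishes. As this holds for all odd $p$, we have
$\pi_n(\Acal_\infty^\bb)[\half]=\pi_n(\Acal_\infty^\bb)\otimes\QQ$. By Charney
and Lee (\cite{charneylee}, see also \cite{CL2}), $H^*(\Acal_\infty^\bb;\QQ)$ is
a polynomial algebra with one generator in degree $2$ and two generators in each
degree $4r+2$, $r\ge1$. For a product of Eilenberg-MacLane spaces the generators
are dual to the rational homotopy groups, and the second assertion follows.
\end{proof}

\begin{remark}\label{rem:compare}
The space studied by Charney and Lee is
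$|B\Wfrak_\infty|=\Omega^\infty\bW(1)$. Since $\delta=-1$ on $K_0(\ZZ)$ and
$K_1(\ZZ)=\ZZ/2$, the sequence \eqref{eq:fiber} and Proposition
\ref{prop:witt}(a) show that after inverting $2$ it is simply connected with
$\pi_2=\ZZ[\half]$. So for every odd prime $p$ we have
$H_2(|B\Wfrak_\infty|;\FF_p)\cong\FF_p$, whereas
$H_2(\Acal_\infty^\bb;\FF_p)=0$. The stacky homotopy type of \cite{CL} and the
actual homotopy type thus differ at every odd prime, already in degree $2$.
\end{remark}

\begin{remark}
Theorem \ref{thm:bb} and the equivalence \eqref{eq:loop} are integral statements,
but the decomposition \eqref{eq:fiber} is not. We do not know whether the
homotopy groups of $\Acal_\infty^\bb$ are also uniquely $2$-divisible. Nor does
our proof give a bound for $g'$ in Corollary \ref{cor:stable}(a).
\end{remark}

\end{document}
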